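\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainclaim}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Lipschitz Isomorphisms and Separable Duals]{The Lipschitz Isomorphism Problem for Banach Spaces with Separable Duals}
\author{Claude}
\date{Autonomous unpublished manuscript}


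\begin{abstract}
Godefroy, Kalton and Lancien~\cite{GKL} proved that the linear structure of $c_0$, and the class of its subspaces, are preserved by Lipschitz isomorphisms. We show that such rigidity is already lost among asymptotic-$c_0$ spaces. We construct a Banach space $Y$ with a shrinking asymptotic-$c_0$ basis which contains no copy of $c_0$ and is Lipschitz isomorphic to $Y\oplus c_0$. The unit balls of the two spaces are Lipschitz isomorphic as well. Thus the Lipschitz isomorphism problem has a negative answer for spaces with separable duals, and even for spaces with summable Szlenk index. It also has a negative answer for isomorphic preduals of $\ell_1$.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Mazur--Ulam and Mankiewicz~\cite{Mankiewicz}, the metric of a real Banach space, or only that of its unit ball, determines the linear structure. Answering a question of Mori and Ozawa~\cite{MO}, Wang, Luo and Tang~\cite{WLT} recently showed that every isometry of the unit ball onto an arbitrary convex set is affine. The \emph{Lipschitz isomorphism problem} asks what is left of this rigidity when distances are preserved only up to a constant factor: are Lipschitz isomorphic Banach spaces linearly isomorphic?

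Aharoni and Lindenstrauss~\cite{AL} gave a nonseparable counterexample. The separable case (see \cite[Problem~3]{Kalton}) was settled negatively in 2026 in two preprints of OpenAI~\cite{OA1,OA2}. The second of them produces a separable space $Z$ without copies of $c_0$ which is Lipschitz isomorphic to $Z\oplus c_0$. Tanaka~\cite{Tanaka} then found nonisomorphic separable spaces at Lipschitz distance one. These theorems assert nothing about the duals or the asymptotic smoothness of the spaces involved.

The known positive results come from two sources. One is differentiation, which needs the Radon--Nikod\'ym property~\cite{HM}. The other is asymptotic smoothness. Godefroy, Kalton and Lancien~\cite{GKL} used it to prove that a space Lipschitz isomorphic to a subspace of $c_0$ embeds linearly in $c_0$, and that a space Lipschitz isomorphic to $c_0$ is isomorphic to $c_0$. It is therefore natural to ask whether a separable dual, or a sufficiently smooth asymptotic structure, restores rigidity. In the hierarchy of asymptotic smoothness studied in \cite{GKL2,CFL}, the class immediately above the subspaces of $c_0$ consists of the asymptotic-$c_0$ spaces, that is, the spaces with summable Szlenk index. We show that the answer is negative already there.

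Banach spaces are real throughout, and $B_X$, $S_X$ are the closed unit ball and the unit sphere of $X$. A \emph{Lipschitz isomorphism} is a Lipschitz bijection with Lipschitz inverse. Finite direct sums carry the maximum norm. For finitely supported vectors $x,y$ and an integer $n$, the notation $n\le x<y$ means $n\le\min\supp x$ and $\max\supp x<\min\supp y$. A basis is \emph{asymptotic-$c_0$} with constant $C$ if
\begin{equation}\label{eq:asymptotic}
 \Bigl\|\sum_{k=1}^n x_k\Bigr\|\le C\max_{k\le n}\norm{x_k}
 \qquad\text{whenever } n\le x_1<\dots<x_n .
\end{equation}

Our main result is the following.

\begin{mainclaim}
There is a Banach space $Y$ with the following properties.
\begin{enumerate}
\item[(i)] $Y$ has a shrinking asymptotic-$c_0$ basis. In particular, $Y^*$ is separable.
\item[(ii)] No subspace of $Y$ is isomorphic to $c_0$.
\item[(iii)] For every separable Banach space $Z$ containing an isomorphic copy of $Y$, and in particular for $Z=Y$, there is a positively homogeneous Lipschitz isomorphism of $Z\oplus c_0$ onto $Z$ which maps $B_{Z\oplus c_0}$ onto $B_Z$.
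\end{enumerate}
\end{mainclaim}

To our knowledge, $Y$ and $Y\oplus c_0$ are the first spaces shown to have separable duals and to be Lipschitz isomorphic without being isomorphic. Part (iii) also yields such a pair among the isomorphic preduals of $\ell_1$ (Corollary~\ref{cor:predual}). The problem for reflexive spaces is not addressed here.

The proof has three steps. We first build a Lipschitz isomorphism $c_0\oplus c_0\to c_0$ which differs from a coordinate projection by a sequence of well localized functions. We enlarge this sequence so that each of its subsequences has a further subsequence which becomes absolutely summable, in the Lipschitz sense, once a single later function is subtracted from each term. The enlarged sequence then provides the coordinates of $Y$, and the norm of $Y$ measures these two-term differences in Tsirelson's space.

Several ideas are taken from \cite{OA2}: the absorption lemma (Lemma~\ref{lem:absorption}), the shift along rows with state-dependent weights, the use of tail cut-offs and local flattening, and the use of a decreasing sequence of exponents. The space in \cite{OA2} is a completion of a space of molecules. We replace it by a sequence space normed by successive differences, in the manner of James~\cite{James}, and this is what gives control of the dual and of the asymptotic structure. It requires a shift whose correction terms are localized in norm, which we construct by a contraction argument.

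\section{Preliminaries}

The first four results are quoted from the literature. The space in the first one is the original space of Tsirelson~\cite{Ts}, which is the dual of the space of Figiel and Johnson~\cite{FJ}.

\begin{theorem}[Tsirelson]\label{thm:tsirelson}
There is a reflexive Banach space $E$ with a normalized $1$-unconditional basis $(e_n)$ such that
\begin{equation}\label{eq:T}
 \Bigl\|\sum_{k=1}^m u_k\Bigr\|_E\le 2\max_{k\le m}\norm{u_k}_E
 \qquad\text{whenever } m\le u_1<\dots<u_m .
\end{equation}
\end{theorem}

\begin{remark}\label{rem:convexification}
The basis of $E$ is boundedly complete. Hence
\begin{equation}\label{eq:unbounded}
 \Bigl\|\sum_{k=1}^m u_k\Bigr\|_E\longrightarrow\infty
 \qquad\text{if } u_1<u_2<\cdots\text{ and }\inf_k\norm{u_k}_E>0 .
\end{equation}
For $p\ge1$ and $u\in c_{00}$, put $\norm{u}_{(p)}=\bigl\|\,|u|^p\bigr\|_E^{1/p}$. This is the norm of the $p$-convexification of $E$. It is dominated by the $\ell_1$-norm, and it satisfies \eqref{eq:T}. Since $|u|^p\le\norm{u}_\infty^{p-p'}|u|^{p'}$, we have
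\begin{equation}\label{eq:interpolation}
 \norm{u}_{(p)}^{p}\le\norm{u}_\infty^{p-p'}\norm{u}_{(p')}^{p'}
 \qquad(1\le p'<p).
\end{equation}
\end{remark}

Proofs of the next two theorems can be found in \cite{AK}.

\begin{theorem}[Sobczyk]\label{thm:sobczyk}
Every bounded linear operator from a subspace of a separable Banach space $Z$ into $c_0$ extends to a bounded linear operator from $Z$ into $c_0$.
\end{theorem}

\begin{theorem}[Bessaga--Pe\l czy\'nski]\label{thm:BP}
If a Banach space with a basis contains an isomorphic copy of $c_0$, then some normalized block sequence is equivalent to the unit vector basis of $c_0$.
\end{theorem}

\begin{theorem}[Freeman--Odell--Schlumprecht \cite{FOS}]\label{thm:FOS}
A Banach space with separable dual which does not contain $c_0$ embeds isomorphically into an $\mathcal L_\infty$-space which does not contain $c_0$ and whose dual is isomorphic to $\ell_1$.
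\end{theorem}

The following lemma is from \cite[Section~2]{OA2}.

\begin{lemma}\label{lem:absorption}
Let $U,V,Z$ be Banach spaces and let $h:U\oplus V\to U$ be a Lipschitz isomorphism. Suppose that $Q:Z\to U$ is bounded and linear, that $K:U\oplus V\to Z$ is Lipschitz, and that
\[
 QK(u,v)=h(u,v)-u\qquad(u\in U,\ v\in V).
\]
Then $T(z,v)=z+K(Qz,v)$ is a Lipschitz isomorphism of $Z\oplus V$ onto $Z$.
\end{lemma}

\begin{proof}
The map $T$ is Lipschitz and $QT(z,v)=h(Qz,v)$. Given $y\in Z$, put $(u,v)=h^{-1}(Qy)$ and $z=y-K(u,v)$. Then $Qz=u$, so $T(z,v)=y$. The identity $QT(z,v)=h(Qz,v)$ shows that this is the only preimage of $y$, and it depends on $y$ in a Lipschitz way.
\end{proof}

We shall also use a covering of the type introduced by Aharoni~\cite{Aharoni}. Balls $B(x,r)$ in a metric space are open.

\begin{lemma}\label{lem:cover}
Let $(\xi_\gamma)_{\gamma\in\N}$ be dense in a metric space $M$ and let $t>0$. Put
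\begin{gather*}
 C_\gamma=B(\xi_\gamma,4t)\setminus\bigcup_{i<\gamma}B(\xi_i,4t),\\
 d_\gamma=t^{-1}\dist(\cdot,C_\gamma),\qquad
 \chi_\gamma=\min\{1,(2-d_\gamma)_+\},
\end{gather*}
where $d_\gamma=\infty$ if $C_\gamma$ is empty. The sets $C_\gamma$ cover $M$. Each $\chi_\gamma$ is $t^{-1}$-Lipschitz, equals $1$ where $d_\gamma\le1$, and vanishes outside $B(\xi_\gamma,6t)$. Every ball of radius $t$ meets only finitely many of the sets $\{\chi_\gamma\ne0\}$.
\end{lemma}

\begin{proof}
Only the last assertion needs an argument. A ball of radius $t$ lies in some $B(\xi_i,2t)$. For $\gamma>i$ the set $C_\gamma$ misses $B(\xi_i,4t)$, so $\chi_\gamma$ vanishes on $B(\xi_i,2t)$.
\end{proof}

\begin{definition}\label{def:null}
A countable family $(\varphi_a)_{a\in A}$ of real functions on a metric space is a \emph{null family} if there are a constant $L$ and a bounded family of \emph{sizes} $s_a>0$ such that:
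\begin{enumerate}
\item[(a)] $\Lip\varphi_a\le L$, $\ |\varphi_a|\le Ls_a$, and $\diam\{\varphi_a\ne0\}\le s_a$ for all $a$;
\item[(b)] for every $r>0$ there is $\delta>0$ such that each ball of radius $\delta$ meets $\{\varphi_a\neq0\}$ for only finitely many $a$ with $s_a\ge r$.
\end{enumerate}
\end{definition}

Different indices may carry the same function. For a null family, $(\varphi_a(x))_{a\in A}\in c_0(A)$ at every point $x$. A finite disjoint union of null families is null.

\section{Main results}

Let $U=c_0(\N^3)$ and $X=U\oplus c_0$. We write $u\in U$ as a family of blocks $u_{n,i}\in c_0$, where $n,i\in\N$. For $x=(u,v)\in X$ we also put $u_{n,0}=v_n\in\R$.

\begin{proposition}\label{prop:shift}
There is a positively homogeneous Lipschitz isomorphism $h:X\to U$ such that the coordinates of
\[
 q(u,v)=h(u,v)-u
\]
form a null family on $S_X$.
\end{proposition}

\begin{proof}
\emph{Step 1: the weights.} Let $\Omega=X\times(0,1]$. For $\omega=(z,\sigma)$ and $\omega'=(z',\sigma')$ in $\Omega$, put
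\begin{gather*}
 |\omega-\omega'|=\max\{\norm{z-z'},|\sigma-\sigma'|\},\\
 \theta(\omega,\omega')=\log\Bigl(1+\frac{|\omega-\omega'|}{\min\{\sigma,\sigma'\}}\Bigr).
\end{gather*}
This is the usual distance ratio metric, and it is separable. For the triangle inequality, assume $\sigma\le\sigma''$ and use $\sigma'\le\sigma+|\omega-\omega'|$ to get
\[
 \Bigl(1+\frac{|\omega-\omega'|}{\sigma}\Bigr)\Bigl(1+\frac{|\omega'-\omega''|}{\sigma'}\Bigr)
 \ge1+\frac{|\omega-\omega''|}{\sigma}.
\]

Apply Lemma~\ref{lem:cover} to $(\Omega,\theta)$ with $t=24$. For $\omega\in\Omega$ and $\eta\in c_0$ define
\[
 W_\omega=(\chi_\gamma(\omega))_{\gamma}\in c_{00},\qquad
 \lambda_\omega(\eta)=\int_0^1\max\{\eta_\gamma:d_\gamma(\omega)\le s\}\,ds .
\]
Each maximum is taken over a nonempty finite set, on which $W_\omega$ equals $1$. Hence $\lambda_\omega$ is $1$-Lipschitz and positively homogeneous, and
\begin{equation}\label{eq:equivariant}
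 \lambda_\omega(\eta+cW_\omega)=\lambda_\omega(\eta)+c\qquad(c\in\R).
\end{equation}
With $\tau=\theta(\omega,\omega')/24$ we also have
\begin{equation}\label{eq:slow}
 \norm{W_\omega-W_{\omega'}}\le\tau,\qquad
 |\lambda_\omega(\eta)-\lambda_{\omega'}(\eta)|\le2\tau\norm{\eta}.
\end{equation}
The first bound is clear, and so is the second if $\tau\ge1$. If $\tau<1$, denote the two integrands by $m$ and $m'$. They are bounded by $\norm\eta$ in absolute value, and $m'(s)\le m(s+\tau)$ for $s\le1-\tau$. Therefore
\[
 \int_0^1m'\le\int_\tau^1m+\tau\norm\eta\le\int_0^1m+2\tau\norm\eta ,
\]
and \eqref{eq:slow} follows by symmetry.

\emph{Step 2: the shift.} For $P=(x,y)\in X\oplus U$ with $x=(u,v)$, put
\[
 \rho_{n,i}(P)=\max\{\norm{u_{n,i-1}},\norm{u_{n,i}},\norm{y_{n,i}},\norm{y_{n,i+1}}\}.
\]
Let $\omega_{n,i}(P)=(x/\norm P,\rho_{n,i}(P)/\norm P)$ if $\rho_{n,i}(P)>0$, and let $\omega_{n,i}(P)$ be a fixed point of $\Omega$ otherwise. Write $W_{n,i}$ and $\lambda_{n,i}$ for the weights at $\omega_{n,i}(P)$, and put
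\[
 \alpha_{n,0}=v_n,\qquad \alpha_{n,i}=\lambda_{n,i}(u_{n,i}),\qquad
 \beta_{n,i-1}=\lambda_{n,i}(y_{n,i})\qquad(i\ge1).
\]
Define $F(P)\in U$ and $G(P)=(\tilde u,\tilde v)\in X$ by
\begin{align*}
 F(P)_{n,i}&=u_{n,i}+(\alpha_{n,i-1}-\alpha_{n,i})W_{n,i},\\
 \tilde u_{n,i}&=y_{n,i}+(\beta_{n,i}-\beta_{n,i-1})W_{n,i},\qquad \tilde v_n=\beta_{n,0}.
\end{align*}
The four scalars multiplying $W_{n,i}$ are bounded by $\rho_{n,i}(P)$, which tends to zero as $(n,i)$ leaves finite sets. So $F$ and $G$ do take values in $U$ and $X$. By \eqref{eq:equivariant}, each of the equations $y=F(P)$ and $x=G(P)$ implies $\alpha=\beta$. Consequently
\begin{equation}\label{eq:equivalence}
 y=F(x,y)\quad\Longleftrightarrow\quad x=G(x,y).
\end{equation}

Let $P'=(x',y')$ be another pair, mark its data by primes, and put $\Delta=\norm{P-P'}$. We claim that
\begin{equation}\label{eq:parameter}
 \min\{\rho_{n,i},\rho'_{n,i}\}\,\theta(\omega_{n,i},\omega'_{n,i})\le2\Delta .
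\end{equation}
We may assume that the minimum is positive. Put $N=\max\{\norm P,\norm{P'}\}$. Then $|\omega_{n,i}-\omega'_{n,i}|\le2\Delta/N$, while the second coordinates of both points are at least $\min\{\rho_{n,i},\rho'_{n,i}\}/N$. This proves \eqref{eq:parameter}.

When comparing two terms with index $(n,i)$, we change the weight on the vector or scalar belonging to the pair with the smaller value of $\rho_{n,i}$. By \eqref{eq:slow} and \eqref{eq:parameter}, this gives
\[
 |\alpha_{n,i}-\alpha'_{n,i}|\le\norm{x-x'}+\Delta/6
\]
and then
\begin{multline*}
 \norm{(\alpha_{n,i-1}-\alpha_{n,i})W_{n,i}-(\alpha'_{n,i-1}-\alpha'_{n,i})W'_{n,i}}\\
 \le2\bigl(\norm{x-x'}+\Delta/6\bigr)+\Delta/6 .
\end{multline*}
The same computation applies to $\beta$, with $y$ in place of $x$. Thus
\begin{equation}\label{eq:contraction}
 \begin{aligned}
 \norm{F(P)-F(P')}&\le3\norm{x-x'}+\Delta/2,\\
 \norm{G(P)-G(P')}&\le3\norm{y-y'}+\Delta/2 .
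 \end{aligned}
\end{equation}
In particular, $F(x,\cdot)$ and $G(\cdot,y)$ are strict contractions. Let $h(x)$ be the fixed point of $F(x,\cdot)$. By \eqref{eq:equivalence}, $h$ is a bijection of $X$ onto $U$. By \eqref{eq:contraction}, both $h$ and $h^{-1}$ are $6$-Lipschitz. Since $F$ is positively homogeneous, so is $h$.

\emph{Step 3: localization.} From now on $x\in S_X$, and all data refer to $P=(x,h(x))$, so that $1\le\norm P\le6$. The coordinates of $q$ are the $7$-Lipschitz functions
\[
 q_{n,i,\gamma}(x)=(\alpha_{n,i-1}-\alpha_{n,i})\,\chi_\gamma(\omega_{n,i}).
\]
Write $\xi_\gamma=(z_\gamma,\sigma_\gamma)$ and $R=e^{144}$. If $q_{n,i,\gamma}(x)\ne0$, then $\rho_{n,i}>0$ and $\theta(\omega_{n,i},\xi_\gamma)<144$. Hence
\begin{equation}\label{eq:localization}
 \norm{\frac{x}{\norm P}-z_\gamma}\le R\sigma_\gamma,\qquad
 \frac{\sigma_\gamma}{R}\le\rho_{n,i}\le6R\sigma_\gamma .
\end{equation}
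Normalization is $12$-Lipschitz on the set of vectors of norm at least $1/6$, and $|q_{n,i,\gamma}|\le2\rho_{n,i}$. So Definition~\ref{def:null}(a) holds with sizes $24R\sigma_\gamma$.

Given $r>0$, put $r'=r/(24R^2)$ and $\delta=r'/12$. Suppose that $q_{n,i,\gamma}$ has size at least $r$ and is nonzero at some $x'\in B(x,\delta)$. By \eqref{eq:localization}, $\rho'_{n,i}\ge r'$. Since $\Delta\le6\delta=r'/2$, we get $\rho_{n,i}\ge r'/2$, which leaves finitely many pairs $(n,i)$. For each of them \eqref{eq:parameter} gives $\theta(\omega_{n,i},\omega'_{n,i})\le2$, and Lemma~\ref{lem:cover} leaves finitely many $\gamma$. This proves Definition~\ref{def:null}(b).
\end{proof}

We now work on the complete separable metric space $M=S_X$. Fix a dense sequence $(\xi_\gamma)$ in $M$. For $k\in\N$, let $\chi_{k,\gamma}$ be the functions of Lemma~\ref{lem:cover} for $t=2^{-k}$. For $l,m\in\N$, put
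\[
 g_{l,m}=\min\bigl\{1,\ \bigl(l\dist(\cdot,\{\xi_1,\dots,\xi_m\})-1\bigr)_+\bigr\}.
\]
This $l$-Lipschitz function vanishes within distance $1/l$ of $\{\xi_1,\dots,\xi_m\}$, and it equals $1$ at distance at least $2/l$ from that set.

\begin{lemma}\label{lem:operations}
If $(\varphi_a)_{a\in A}$ is a null family on $M$, then so are
\begin{equation}\label{eq:tail}
 g_{l,m}\,\varphi_a\qquad(a\in A,\ m\in\N),
\end{equation}
for each fixed $l$, and
\begin{equation}\label{eq:flatten}
 \chi_{k,\gamma}\cdot\bigl(\varphi_a-\varphi_a(\xi_\gamma)\bigr)
 \qquad(a\in A,\ k,\gamma\in\N,\ 2^{-k}\le s_a).
\end{equation}
\end{lemma}

\begin{proof}
Give $g_{l,m}\varphi_a$ the size $s_a$. Condition (a) holds because the functions $\varphi_a$ are uniformly bounded. On a ball of radius at most $1/(2l)$, the function $g_{l,m}$ vanishes for all large $m$. Condition (b) therefore follows from that of the original family.

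Consider a function \eqref{eq:flatten}, and put $t=2^{-k}$. Where $\chi_{k,\gamma}\neq0$ we have $|\varphi_a-\varphi_a(\xi_\gamma)|\le6Lt$. So the function is bounded by $6Lt$ and is $7L$-Lipschitz, and we give it the size $12t$. If $12t\ge r$, then $k$ takes finitely many values and $s_a\ge r/12$. Let $\delta$ be the smaller of $r/12$ and the radius which (b) provides for the original family and the threshold $r/12$. A ball of radius $\delta$ meets $\{\chi_{k,\gamma}\ne0\}$ for finitely many of these pairs $(k,\gamma)$. If \eqref{eq:flatten} is not identically zero on the ball, then $\varphi_a$ is nonzero somewhere on the ball or at one of the finitely many corresponding points $\xi_\gamma$. This leaves finitely many $a$.
\end{proof}

Let $(\varphi_a)_{a\in A_1}$, with $A_1=\N^3$, be the coordinates of $q$ on $M$. Given $(\varphi_a)_{a\in A_j}$, obtain $(\varphi_a)_{a\in A_{j+1}}$ by adjoining, under new indices, the family \eqref{eq:flatten} and the families \eqref{eq:tail} for $l=1,\dots,j$. All these families are null. We identify the countable set $\bigcup_jA_j$ with $\N$ in an arbitrary way. Choose $L_1<L_2<\cdots$ such that
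\[
 L_j\ge j,\qquad \Lip\varphi_a\le L_j,\qquad |\varphi_a|\le L_j\qquad(a\in A_j).
\]

\begin{definition}\label{def:list}
A \emph{$j$-list} is a finite sequence $a_1<b_1<\dots<a_m<b_m$ in $A_j$ such that the functions $f_i=\varphi_{a_i}-\varphi_{b_i}$ satisfy
\begin{equation}\label{eq:list}
 \sum_{i}|f_i(x)|\le L_j,\qquad
 \sum_{i}|f_i(x)-f_i(y)|\le L_j\norm{x-y}
\end{equation}
for all $x,y\in M$.
\end{definition}

A $j$-list is also a $(j+1)$-list, and it remains a $j$-list if some of the pairs $(a_i,b_i)$ are deleted.

\begin{proposition}\label{prop:lists}
Let $B\subset A_j$ be infinite, and let $\nu:\N\to\N$ satisfy $\nu(n)\ge n$ for all $n$. There are $j'\ge j$ and an infinite sequence $a_1<b_1<a_2<b_2<\cdots$ with
\begin{equation}\label{eq:late}
 a_i\in B,\qquad b_i>\nu(a_i),\qquad a_{i+1}>\nu(b_i),
\end{equation}
such that $a_1<b_1<\dots<a_m<b_m$ is a $j'$-list for every $m$.
\end{proposition}

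\begin{proof}
Let $L$ and $s_a$ be the constant and the sizes of $(\varphi_a)_{a\in A_j}$. It suffices to find a sequence contained in one set $A_{j''}$ for which \eqref{eq:list} holds with some finite constant, since we may then take $j'$ large. The terms are chosen one after another, each from an infinite set of candidates, so \eqref{eq:late} can always be arranged.

If the functions $f_i$ are uniformly bounded, uniformly Lipschitz and disjointly supported, then the required estimates hold, because at most two of them are nonzero on a given pair of points. We distinguish three cases.

\emph{Case 1: $s_a\ge r>0$ for infinitely many $a\in B$.} Take $\delta$ from Definition~\ref{def:null}(b), and fix $l$ with $2/l\le\delta$. Choose the $a_i$ among these indices, and choose $b_i$ with $\varphi_{b_i}=g_{l,m_i}\varphi_{a_i}$, where $m_1<m_2<\cdots$. Then $f_i=(1-g_{l,m_i})\varphi_{a_i}$ vanishes outside $\bigcup_{\gamma\le m_i}B(\xi_\gamma,\delta)$. By (b), we can choose $a_{i+1}$ so that $\varphi_{a_{i+1}}$ vanishes on this union. The functions $f_i$ are then disjointly supported.

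If Case 1 does not occur, then $s_a\to0$ along $B$. Pick $x_a\in\{\varphi_a\ne0\}$, taking any point of $M$ if this set is empty. After shrinking $B$, the points $x_a$ are either uniformly separated or convergent.

\emph{Case 2: the points $x_a$ are uniformly separated.} Apart from finitely many, the functions $\varphi_a$, $a\in B$, are disjointly supported. It suffices to take $\varphi_{b_i}=g_{1,m_i}\varphi_{a_i}$ with $m_i$ large.

\emph{Case 3: $x_a\to x$.} Having chosen $a_i$, take a large $k_i$ such that $t_i=2^{-k_i}$ satisfies $t_i\le s_{a_i}$ and, for $i>1$, also $t_i\le t_{i-1}/10$. Let $\gamma_i$ be the index of the cell containing $x$ in the covering at scale $t_i$, and choose $b_i$ with
\[
 \varphi_{b_i}=\chi_{k_i,\gamma_i}\cdot(\varphi_{a_i}-c_i),\qquad c_i=\varphi_{a_i}(\xi_{\gamma_i}).
\]
Put $B_i=B(x,t_i)$. The function $\chi_{k_i,\gamma_i}$ equals $1$ on $B_i$ and vanishes outside $B(x,10t_i)$. Next choose $a_{i+1}$ so that $s_{a_{i+1}}\le t_i$ and $\varphi_{a_{i+1}}$ vanishes outside $B_i$.

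With these choices,
\[
 f_i=c_i\ \text{ on }B_i,\qquad f_{i+1}=0\ \text{ outside }B_i .
\]
Moreover $\Lip f_i\le8L$, $|c_i|\le Ls_{a_i}$, $|f_i|\le7Ls_{a_i}$ and $\sum_{n>i}s_{a_n}\le\frac{10}{9}t_i$. In particular $\sum_i|f_i|$ is bounded.

Let $y,z\in M$ be distinct. Let $i$ and $i'$ be the least indices with $y\notin B_i$ and $z\notin B_{i'}$, where the index of the point $x$ is $\infty$. We may assume $i\le i'$. Then $f_n(y)=f_n(z)$ for $n<i$ and for $n>i'$. The indices $n=i,i'$ contribute at most $16L\norm{y-z}$ to the second sum in \eqref{eq:list}. For $i<n<i'$ we have $|f_n(y)-f_n(z)|=|c_n|$. If such an $n$ exists, then $z\in B_{i+1}$, so $\norm{y-z}\ge\frac9{10}t_i$ and
\[
 \sum_{i<n<i'}|c_n|\le\tfrac{10}{9}Lt_i\le2L\norm{y-z}.
\]
Hence $\sum_n|f_n(y)-f_n(z)|\le18L\norm{y-z}$.
\end{proof}

We can now define the space $Y$. Put
\[
 p_j=1+1/j,\qquad \kappa_j=2^{-j}/L_j .
\]
For a real sequence $z=(z(a))_{a\in\N}$, let
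\begin{equation}\label{eq:level}
 |z|_j=\max\Bigl\{\sup_{a\in A_j}|z(a)|,\ \
 \sup\Bigl\|\sum_{i}\bigl(z(a_i)-z(b_i)\bigr)e_{a_i}\Bigr\|_{(p_j)}\Bigr\},
\end{equation}
where the second supremum runs over all $j$-lists. For an interval $I\subset\N$, let $Iz$ be the sequence which equals $z$ on $I$ and vanishes elsewhere. A \emph{system} consists of finite intervals $I_1<\dots<I_m$ together with pairwise distinct \emph{levels} $j_1,\dots,j_m\in\N$. For $z\in c_{00}$, let
\begin{equation}\label{eq:norm}
 \norm z=\sup\Bigl\|\sum_{i=1}^m\kappa_{j_i}\,|I_iz|_{j_i}\,e_{\min I_i}\Bigr\|_E ,
\end{equation}
the supremum being taken over all systems. The space $Y$ is the completion of $c_{00}$ for this norm.

\begin{lemma}\label{lem:basis}
Let $I$ be a finite interval. Then $|Iz|_j\le3|z|_j$ for every sequence $z$. For $z\in c_{00}$,
\begin{equation}\label{eq:comparison}
 \kappa_j|Iz|_j\le\norm z\le3\sum_{i=1}^\infty\kappa_i|z|_i,
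 \qquad \norm{Iz}\le2\norm z .
\end{equation}
In particular, \eqref{eq:norm} is a norm, and the unit vectors form a basis $(y_a)$ of $Y$.
\end{lemma}

\begin{proof}
In a $j$-list, the pairs contained in $I$ form a $j$-list, and at most two pairs have exactly one member in $I$. Each of the latter contributes at most $\sup_{a\in A_j}|z(a)|$. This gives $|Iz|_j\le3|z|_j$.

The first inequality in \eqref{eq:comparison} comes from a system with one interval. The second follows from the triangle inequality, since the levels of a system are distinct. As $|z|_j\le\norm z_{\ell_1}$ and $\bigcup_jA_j=\N$, we see that $0<\norm z<\infty$ for $z\ne0$.

Finally, intersect the intervals of a system with $I$ and discard the empty ones. Only the first remaining interval can have a new minimum. Its term is at most $\norm z$, and the other terms come from a system applied to $z$. Hence $\norm{Iz}\le2\norm z$.
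\end{proof}

\begin{proposition}\label{prop:asymptotic}
The basis $(y_a)$ is asymptotic-$c_0$ with constant $26$, and it is shrinking.
\end{proposition}

\begin{proof}
Let $n\le x_1<\dots<x_n$ with $\norm{x_k}\le1$, and put $z=\sum_kx_k$. Partition $\{n,n+1,\dots\}$ into intervals $J_1<\dots<J_n$ with $\supp x_k\subset J_k$. We first show that
\begin{equation}\label{eq:eight}
 \kappa_j|Iz|_j\le8
\end{equation}
for every $j$ and every finite interval $I$. By \eqref{eq:comparison}, $\kappa_j|z(a)|\le1$ for $a\in A_j$.

Fix a $j$-list, and consider the vector which it defines in \eqref{eq:level} for the sequence $\kappa_jIz$. The pairs contained in $J_k$ give a vector supported in $J_k$, whose norm is at most $\kappa_j|Ix_k|_j\le1$. By \eqref{eq:T}, these $n$ vectors contribute at most $2$ in total. Every other pair with a nonzero term satisfies $a_i<\min J_k\le b_i$ for some $k$. There are at most $n$ such pairs, each coefficient is at most $2$ in absolute value, and at most one of them has $a_i<n$. By \eqref{eq:T} they contribute at most $2+4$. This proves \eqref{eq:eight}.

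Now fix a system in \eqref{eq:norm}. The intervals contained in $J_k$ give a vector of $E$ supported in $J_k$, whose norm is at most $\norm{x_k}\le1$. Together these vectors contribute at most $2$. Every other interval with a nonzero term contains both $\min J_k-1$ and $\min J_k$ for some $k$. There are at most $n$ such intervals, and at most one of them starts before $n$. By \eqref{eq:eight} and \eqref{eq:T} they contribute at most $8+16$. Thus $\norm z\le26$.

If the basis were not shrinking, there would be $f\in Y^*$ and a normalized block sequence on which $f\ge1$. Summing $n$ of these blocks supported after $n$ would give $n\le26\norm f$ for all $n$.
\end{proof}

\begin{proposition}\label{prop:noc0}
The space $Y$ contains no isomorphic copy of $c_0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:BP}, it suffices to show that every normalized block sequence $(x_n)$ has a subsequence with unbounded partial sums.

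\emph{Case 1: $|x_n|_j\to0$ as $n\to\infty$, for every $j$.} Let $J_n$ be the smallest interval containing $\supp x_n$. Choose a system which gives $x_n$ a value greater than $1/2$ in \eqref{eq:norm}, and discard the intervals missing $J_n$. Either the first term has norm at least $1/4$, or the sum of the other terms does. Keep the corresponding intervals and intersect them with $J_n$. We obtain a system inside $J_n$ which gives $x_n$ a value at least $1/4$.

For fixed $j_0$, the terms with levels at most $j_0$ have total norm at most $3\sum_{j\le j_0}\kappa_j|x_n|_j$, and this tends to zero. By induction we therefore find $n_1<n_2<\cdots$ and systems inside $J_{n_i}$ which give $x_{n_i}$ a value at least $1/8$ and have no level in common. Let $u_1<u_2<\cdots$ be the corresponding vectors of $E$. The union of the first $m$ systems is a system, so by \eqref{eq:unbounded},
\[
 \Bigl\|\sum_{i=1}^mx_{n_i}\Bigr\|\ge\Bigl\|\sum_{i=1}^mu_i\Bigr\|_E\longrightarrow\infty .
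\]

\emph{Case 2: after passing to a subsequence, $|x_n|_j>c>0$ for some $j$ and all $n$.} Put $\mu_n=\sup_{a\in A_j}|x_n(a)|$. If $\mu_n\le c$, then some $j$-list gives, in \eqref{eq:level}, a vector $u$ with $\norm u_{(p_j)}>c$. This list is also a $(j+1)$-list, so $\norm u_{(p_{j+1})}\le1/\kappa_{j+1}$. Since $\norm u_\infty\le2\mu_n$, inequality \eqref{eq:interpolation} gives
\[
 c^{p_j}\le(2\mu_n)^{p_j-p_{j+1}}\,\kappa_{j+1}^{-p_{j+1}} .
\]
Hence there are $c'>0$ and indices $a(n)\in A_j$ with $|x_n(a(n))|\ge c'$ for all $n$.

Let $B=\{a(n):n\in\N\}$. For $k\in\N$, let $\nu(k)$ be the largest point in the support of the first block $x_n$ supported after $k$. Take $j'$ and $a_1<b_1<\cdots$ from Proposition~\ref{prop:lists}, and write $a_i=a(n_i)$. By \eqref{eq:late},
\[
 \max\supp x_{n_i}<b_i<\min\supp x_{n_{i+1}} .
\]
So $z=\sum_{i\le m}x_{n_i}$ satisfies $|z(a_i)-z(b_i)|\ge c'$ for $i\le m$. By \eqref{eq:comparison} and \eqref{eq:unbounded},
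\[
 \norm z\ge\kappa_{j'}|z|_{j'}\ge\kappa_{j'}\,c'\,\Bigl\|\sum_{i=1}^me_{a_i}\Bigr\|_E^{1/p_{j'}}\longrightarrow\infty . \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lifting}
There are a bounded linear operator $Q:Y\to U$ and a positively homogeneous Lipschitz map $K:X\to Y$ such that $QK=q$.
\end{proposition}

\begin{proof}
For $x\in M$, let $z_x=(\varphi_a(x))_{a\in\N}$. By \eqref{eq:list} and the choice of $L_j$,
\begin{equation}\label{eq:zx}
 |z_x|_j\le L_j,\qquad |z_x-z_{x'}|_j\le L_j\norm{x-x'} .
\end{equation}
We claim that the series $K(x)=\sum_a\varphi_a(x)y_a$ converges in $Y$. Put
\[
 \varepsilon_{j,n}=\sup\{|\varphi_a(x)|:a\in A_j,\ a\ge n\}.
\]
Since $(\varphi_a)_{a\in A_j}$ is a null family, $\varepsilon_{j,n}\to0$ as $n\to\infty$. Let $I$ be a finite interval with $\min I\ge n$. The pairs of a $j$-list which lie in $I$ give a vector with $\ell_1$-norm at most $L_j$ and supremum norm at most $2\varepsilon_{j,n}$. Apply \eqref{eq:interpolation} with $p'=1$, and add the at most two pairs cut by $I$. We get
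\[
 |Iz_x|_j\le2\varepsilon_{j,n}+\bigl((2\varepsilon_{j,n})^{p_j-1}L_j\bigr)^{1/p_j}.
\]
Also $\kappa_j|Iz_x|_j\le3\cdot2^{-j}$. By \eqref{eq:comparison} and dominated convergence, $\norm{Iz_x}\to0$ as $\min I\to\infty$. This proves the claim.

Lemma~\ref{lem:basis} and \eqref{eq:zx} show that $K$ is bounded by $9$ and is $9$-Lipschitz on $M=S_X$. Its positively homogeneous extension to $X$ is therefore Lipschitz.

Let $Qz=(z(a))_{a\in A_1}$ for $z\in c_{00}$. By \eqref{eq:comparison}, $Q$ extends to an operator from $Y$ into $c_0(A_1)=U$ with $\norm Q\le1/\kappa_1$. We have $QK=q$ on $S_X$, and hence on $X$ by homogeneity.
\end{proof}

\begin{mainclaim}
There is a Banach space $Y$ with the following properties.
\begin{enumerate}
\item[(i)] $Y$ has a shrinking asymptotic-$c_0$ basis. In particular, $Y^*$ is separable.
\item[(ii)] No subspace of $Y$ is isomorphic to $c_0$.
\item[(iii)] For every separable Banach space $Z$ containing an isomorphic copy of $Y$, and in particular for $Z=Y$, there is a positively homogeneous Lipschitz isomorphism of $Z\oplus c_0$ onto $Z$ which maps $B_{Z\oplus c_0}$ onto $B_Z$.
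\end{enumerate}
\end{mainclaim}

\begin{proof}
Parts (i) and (ii) are Propositions~\ref{prop:asymptotic} and~\ref{prop:noc0}. For (iii), identify $Y$ with its copy in $Z$, and take $K$ and $Q$ from Proposition~\ref{prop:lifting}. Since $U$ is isometric to $c_0$, Theorem~\ref{thm:sobczyk} extends $Q$ to $Z$. By Proposition~\ref{prop:shift} and Lemma~\ref{lem:absorption},
\[
 T(z,v)=z+K(Qz,v)
\]
is a positively homogeneous Lipschitz isomorphism of $Z\oplus c_0$ onto $Z$.

The map $w\mapsto T(w)/\norm{T(w)}$ is Lipschitz from $S_{Z\oplus c_0}$ to $S_Z$. By homogeneity, its inverse is the Lipschitz map $z\mapsto T^{-1}(z)/\norm{T^{-1}(z)}$. The positively homogeneous extensions of these two maps are mutually inverse, Lipschitz and norm-preserving. This proves (iii).
\end{proof}

\begin{remark}
A space with a shrinking asymptotic-$c_0$ basis has summable Szlenk index, and for every $p<\infty$ it has an equivalent asymptotically uniformly smooth norm of power type $p$; see \cite{GKL2,CFL}. Both $Y$ and $Y\oplus c_0$ have these properties. The Main Theorem would be false with ``subspace of $c_0$'' in place of (i), since every infinite-dimensional subspace of $c_0$ contains $c_0$. It would also be false for a space $Y$ with the Radon--Nikod\'ym property, by differentiation~\cite{HM}.
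\end{remark}

Aharoni~\cite{Aharoni} showed that every separable metric space admits a bi-Lipschitz embedding into $c_0$. This gives the last assertion of the first corollary, and the rest is contained in the Main Theorem.

\begin{corollary}\label{cor:asplund}
There are two nonisomorphic Banach spaces with separable duals and summable Szlenk index which are Lipschitz isomorphic, as are their unit balls and their unit spheres. One of them contains $c_0$. The other does not, although it contains a bi-Lipschitz copy of every separable metric space.
\end{corollary}

\begin{corollary}\label{cor:predual}
Let $Z_0$ be a Banach space with separable dual which does not contain $c_0$. Then $Z_0$ embeds isomorphically into an $\mathcal L_\infty$-space $Z$ such that $Z$ and $Z\oplus c_0$ are Lipschitz isomorphic but not isomorphic, and both have duals isomorphic to $\ell_1$.
\end{corollary}

\begin{proof}
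The space $Z_0\oplus Y$ has a separable dual. It does not contain $c_0$, because an operator on $c_0$ with values in a space not containing $c_0$ is compact. By Theorem~\ref{thm:FOS}, it embeds into an $\mathcal L_\infty$-space $Z$ which does not contain $c_0$ and whose dual is isomorphic to $\ell_1$. This space is separable and is not isomorphic to $Z\oplus c_0$. Part (iii) of the Main Theorem completes the proof.
\end{proof}

\end{document}
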